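\documentclass{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{enumerate}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\MA}{\mathcal{A}}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dv}{div}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Optimal constants for Morse area and Scharlemann--Thompson width}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\tableofcontents

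\begin{abstract}
Hoffoss and Maher proved that the Morse area of a closed hyperbolic
$3$-manifold is comparable to its Scharlemann--Thompson width. We find
the optimal slope on both sides of this comparison. The upper slope is
$4\pi$. The lower slope is half the infimal area of a quasi-Fuchsian
surface of genus two, and lies strictly between $\pi$ and $3.6$. We
also find the optimal lower slopes for arbitrary metrics with a lower
bound on Ricci or scalar curvature.
\end{abstract}

\section{Introduction}

All $3$-manifolds in this paper are orientable, and the closed ones
are connected. The \emph{Morse area} of a closed Riemannian
$3$-manifold $M$ is
\[ \MA(M) = \inf_f \, \max_t \, \area(f^{-1}(t)), \]
where $f$ ranges over the Morse functions $M \to \R$. For hyperbolic
$M$, Hoffoss and Maher \cite{hm} compared $\MA(M)$ with an invariant
of handle decompositions that goes back to Scharlemann and Thompson
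\cite{st}. We determine the best constants in this comparison, and we
begin with the definitions.

Unless we say otherwise, surfaces are closed, orientable and embedded.
They may be disconnected, and the \emph{genus} of a surface is the
total genus of its components. A \emph{surgery} compresses a surface
along a disc whose interior misses the surface; the boundary of the
disc may be inessential. The inverse operation is \emph{adding a
tube}. Surgery does not increase genus, and a tube increases it by at
most one.

A \emph{compression body} $C$ is built from $S \times [0,1]$ by
attaching $2$-handles and $3$-handles on the side $S \times \{0\}$. We
write $\partial_+ C = S \times \{1\}$, and $\partial_- C$ for the rest
of the boundary. A \emph{linear splitting} of $M$ divides it into
compression bodies $C_1, \ldots, C_{2n}$, which meet along the
\emph{thick} surfaces $H_i = \partial_+ C_{2i-1} = \partial_+ C_{2i}$
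and the \emph{thin} surfaces $T_i = \partial_- C_{2i} = \partial_-
C_{2i+1}$, where $\partial_- C_1 = \partial_- C_{2n} = \emptyset$. The
\emph{Scharlemann--Thompson width}, or \emph{linear width}, $w(M)$ is
the least value of $\max_i \genus(H_i)$ over all linear splittings.
Grouping the handles of a handle decomposition gives a linear
splitting whose thick surfaces are among its level surfaces. We allow
spheres in the thin surfaces, while \cite{hm} does not. For hyperbolic
$M$ the two conventions give the same width, by Proposition
\ref{prop:thin}.

\subsection{Results}

The main theorem of \cite{hm} states that
\[ K \, w(M) \le \MA(M) \le 4\pi \, w(M) \]
for closed hyperbolic $M$. Here $K > 0$ is a universal constant that
comes from the Margulis Lemma and is not computed. The right hand
inequality was conditional on a statement of Pitts and Rubinstein,
which has since been proved by Ketover, Liokumovich and Song
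\cite{kls}. A version for maps to graphs appears in \cite{hm2}.

Our lower bound involves the following number.

\begin{definition}
Let $2\alpha$ be the infimum of the areas of all homotopy equivalences
$F \to \HH^3/\Gamma$, where $F$ is the closed surface of genus two and
$\Gamma < \mathrm{PSL}_2(\mathbb{C})$ ranges over the quasi-Fuchsian
groups isomorphic to $\pi_1 F$.
\end{definition}

\begin{theorem} \label{theorem:main}
There is a constant $b$ such that every closed hyperbolic $3$-manifold
$M$ satisfies
\[ \alpha \, w(M) - b \le \MA(M) \le 4\pi \, (w(M) - 1). \]
Both slopes are optimal: over all closed hyperbolic $3$-manifolds,
\[ \liminf_{w(M) \to \infty} \frac{\MA(M)}{w(M)} = \alpha
\qquad \text{and} \qquad
\limsup_{w(M) \to \infty} \frac{\MA(M)}{w(M)} = 4\pi. \]
Furthermore $\pi < \alpha < 3.6$, and the explicit inequality
$\pi (w(M) - 6) \le \MA(M)$ holds for every $M$.
\end{theorem}

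A linear lower bound persists, with a smaller slope, for metrics that
are far from hyperbolic.

\begin{theorem} \label{theorem:variable}
There is a constant $b$ with the following property. Let $M$ be a
closed $3$-manifold which admits a hyperbolic metric, and give $M$ an
arbitrary Riemannian metric.
\begin{enumerate}[(i)]
\item If $\Ric \ge -2$, then $\MA(M) \ge \pi \, w(M) - b$.
\item If the scalar curvature is at least $-6$, then
$\MA(M) \ge \frac{2\pi}{3} \, w(M) - b$.
\end{enumerate}
Neither slope can be increased, whatever the value of $b$.
\end{theorem}

The lower bounds rest on a structure theorem with no curvature
hypothesis. A metric is \emph{bumpy} if no closed immersed minimal
surface has a non-trivial Jacobi field. Such metrics are dense in the
smooth topology, by White \cite{white}.

\begin{theorem} \label{theorem:structure}
Let $M$ be a closed $3$-manifold with a bumpy metric, and let
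$A > \MA(M)$. Then $M$ has a handle decomposition in which each level
surface is obtained from a minimal surface, of area at most $A$ and
Morse index at most one, by isotopies, surgeries, deletions of
components, and the addition of at most one tube.
\end{theorem}

The upper bound in Theorem \ref{theorem:main} is a short deduction
from results of Ketover \cite{ketover} and Chambers and Liokumovich
\cite{cl}; what is new on that side is its optimality. Uhlenbeck
observed that a connected stable minimal surface of genus $g$ in a
hyperbolic $3$-manifold has area at least $2\pi(g-1)$, see Hass
\cite{hass}. Brock and Dunfield \cite{bd} used this to compare the
Thurston and least area norms, and Mazet and Rosenberg \cite{mr} give
an estimate for index one. Decompositions along stable minimal surfaces
are used by Song \cite{song}, Liokumovich and Maximo \cite{lm}, and
Marques and Neves \cite{mn}. The additional point in Theorem
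\ref{theorem:structure} is that the pieces are linearly ordered, with
the \emph{total} area of each level controlled by the Morse area.

Our constants are optimal as slopes. We do not find a closed form for
$\alpha$, the best value of $b$, or the best value of $K$ when
manifolds of small width are included.

\subsection{Outline}

Section \ref{section:lower} proves the lower bounds. A Morse function
gives an increasing path of functions with controlled Allen--Cahn
energy. The gradient flow preserves order, and it turns this path into
a chain of critical points of index at most one, with no critical
point between consecutive ones. In the singular limit we obtain nested
regions with minimal boundary, and the absence of intermediate
critical points forces each step of the chain to be a compression body
together with some $I$-bundles. This proves Theorem
\ref{theorem:structure}. We then compare area with genus, one
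component at a time. The least area per unit genus occurs in genus
two, and thin position lets us ignore the genus two components that
are compressible. This is where $\alpha$ comes from.

Section \ref{section:upper} proves the upper bound. In Section
\ref{section:sharp} we start from a surface $F$ in a closed hyperbolic
manifold, and build covers in which an efficient sweepout consists
mostly of many lifts of $F$. Taking $F$ to have genus two and small
area gives the slope $\alpha$. Taking $F$ to be totally geodesic of
large genus gives the slope $4\pi$.

\section{Morse area bounds Scharlemann--Thompson width}
\label{section:lower}

In Sections \ref{section:ac} to \ref{section:handles} we prove Theorem
\ref{theorem:structure}, so there we fix a closed $3$-manifold $M$
with a bumpy metric, and a number $A > \MA(M)$.

\subsection{Chains of Allen--Cahn solutions} \label{section:ac}

Let $\psi(s) = \tanh(s/\sqrt2)$ and $\sigma = \int_\R (\psi')^2$. For
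$\e > 0$ and $h$ in the Sobolev space $H^2(M) \subset C^{0,1/2}(M)$,
define
\[ E_{\e,h}(u) = \frac1\sigma \int_M \frac\e2 |\nabla u|^2 +
\frac{(1-u^2)^2}{4\e} - h \left( u - \frac{u^3}{3} \right), \]
and write $E_\e = E_{\e,0}$. The functions $u$ always take values in
$[-1,1]$. A \emph{solution} is a critical point, that is,
\begin{equation} \label{eq:ac}
-\e \Delta u + \e^{-1}(u^3 - u) = h (1-u^2).
\end{equation}
The constants $\pm 1$ are solutions, and for small $h$ they are
strictly stable. By the strong maximum principle, distinct solutions
with $u \le u'$ satisfy $u < u'$ everywhere. A \emph{monotone path} is
a pointwise non-decreasing family of $H^1$ functions which is
continuous in $C^0(M)$.

\begin{proposition} \label{prop:path}
There is an $A' < A$ such that, for all small $\e$, there is a
monotone path from $-1$ to $1$ on which $E_\e \le A'$.
\end{proposition}

\begin{proof}
Choose a Morse function $f$ whose level sets have area at most
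$A_0 < A$. Let $\nu_\tau$ be the area measure of $f^{-1}(\tau)$
divided by $|\nabla f|$. Near a critical point $p$, the function
$|\nabla f|$ is comparable to the distance from $p$, and each level
set has area $O(r^2)$ in $B(p,r)$. So $\nu_\tau(B(p,r)) = O(r)$
uniformly in $\tau$, and the measures $\nu_\tau$ are bounded and
weakly continuous in $\tau$. For small $\eta > 0$, the function
$\rho = (|\nabla f|^2 + \eta^2)^{1/2}$ therefore satisfies
$\sup_\tau \int \rho \, d\nu_\tau < A$.

Put $s = (t-f)/(\e\rho)$ and $u_t = \psi(s)$, for
$t \in [-\infty,\infty]$. This is a monotone path. We have
$|\nabla s| \le \e^{-1} + c|s|$, with $c$ independent of $\e$ and $t$,
and $(1-\psi^2)^2/4 = (\psi')^2/2$. The coarea formula gives
\[ E_\e(u_t) \le \frac1\sigma \int_\R \int_M \psi'(y/\rho)^2 \,
(1 + c\e|y|/\rho)^2 \, d\nu_{t - \e y} \, dy . \]
As $\e \to 0$, the right hand side tends to $\int \rho \, d\nu_t$,
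uniformly in $t$.
\end{proof}

A \emph{saturated chain} is a sequence of solutions
$u_0 < \cdots < u_k$ with no solution strictly between two consecutive
terms. We write $[u,u']$ for the set of $H^1$ functions between $u$
and $u'$, and local minimizers are taken with respect to the $L^1$
topology. The next argument is in the style of the theory of order
preserving flows, see Matano \cite{matano} and Hirsch \cite{hirsch}.

\begin{proposition} \label{prop:chain}
For all small $\e$ there are arbitrarily small $h \in H^2(M)$ for
which there is a saturated chain from $-1$ to $1$ whose members have
index at most one and satisfy $E_{\e,h} < A$. Two consecutive members
$u < u'$ are never both local minimizers of $E_{\e,h}$ on $[u,u']$.
\end{proposition}

\begin{proof}
The map $u \mapsto (-\e\Delta u + \e^{-1}(u^3-u))/(1-u^2)$, from
$\{ u \in H^4(M) : |u| < 1 \}$ to $H^2(M)$, is smooth and Fredholm of
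index zero. By the Sard--Smale theorem it has arbitrarily small
regular values $h$. For these, all solutions of \eqref{eq:ac} are
non-degenerate, and so by elliptic estimates there are only finitely
many. Write $E = E_{\e,h}$. The $L^2$ gradient flow of $E$ preserves
order, decreases $E$, and depends continuously on the initial data in
$C^0$. Each trajectory converges in $C^1$ to a solution.

\begin{claim} \label{claim:flow}
If two solutions are joined by a monotone path $\gamma$ on which
$E \le e$, then they are joined by a saturated chain on which
$E \le e$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:flow}]
Let $\omega(s)$ be the limit of the trajectory starting at
$\gamma(s)$. Then $\omega$ is monotone, so its image is a chain of
solutions with $E \le e$. Let $z < z'$ be consecutive in this chain,
and let $s_0$ be the common endpoint of the intervals $\omega^{-1}(z)$
and $\omega^{-1}(z')$. By symmetry we may suppose $\omega(s_0) = z$.
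If $y$ is a solution with $z < y < z'$, then at some finite time the
trajectory of $\gamma(s_0)$ is strictly below $y$. The same holds for
all $s$ near $s_0$, so $\omega(s) \le y$ for these $s$. This is
impossible, as some of them have $\omega(s) = z'$.
\end{proof}

By Proposition \ref{prop:path} and the claim, for small $h$ there is a
saturated chain from $-1$ to $1$ with $E < A$. Choose one for which
the list of energies, in non-increasing order, is lexicographically
least. Suppose that a member $v$, with neighbors $v_- < v < v_+$, has
index at least two. Let $\phi_1 > 0$ and $\phi_2$ be the first two
eigenfunctions at $v$, scaled so that $|\phi_2| \le \phi_1$. For small
$\eta > 0$ the path
\[ s \mapsto v + \eta \big( s\phi_1 + (1-|s|)\phi_2 \big),
\qquad -1 \le s \le 1, \]
is monotone, lies in $[v_-,v_+]$, and has $E < E(v)$. Its upper
endpoint $v + \eta\phi_1$ is a strict subsolution. So the trajectory
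of this endpoint increases to a solution, which must be $v_+$.
Likewise the trajectory of $v - \eta\phi_1$ decreases to $v_-$.
Together these give a monotone path from $v_-$ to $v_+$ on which
$\max E < E(v)$. By the claim we may replace $v$ by solutions of
smaller energy, contradicting the choice of chain.

Finally, suppose that $u$ and $u'$ both locally minimize $E$ on
$[u,u']$. Testing with the first eigenfunctions shows that both are
stable, hence strictly stable. Their basins of attraction then divide
the segment from $u$ to $u'$ into two disjoint non-empty open sets,
which is impossible.
\end{proof}

\subsection{Nested minimal surfaces}

A \emph{region} is a compact smooth codimension zero submanifold of
$M$, possibly empty, and it is \emph{minimal} if its boundary is a
minimal surface. For $\Omega \subset M$, let $\chi_\Omega$ be $1$ on
$\Omega$ and $-1$ elsewhere, and let $\Per(\Omega)$ be the perimeter.
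We use the following known results.

\begin{theorem} \label{theorem:tools}
Let $M$ be closed and bumpy, and let $\e_j \to 0$.
\begin{enumerate}[(i)]
\item \emph{(Modica \cite{modica}.)} If $E_{\e_j}(u_j)$ is bounded,
then a subsequence of $u_j$ converges in $L^1$ to some $\chi_\Omega$,
and along it $\Per(\Omega) \le \liminf E_{\e_j}(u_j)$. For each set
$\Omega$ of finite perimeter there are $v_j \to \chi_\Omega$ with
$E_{\e_j}(v_j) \to \Per(\Omega)$.
\item \emph{(Chodosh and Mantoulidis \cite{cm}, with
\cite{ht,guaraco,gaspar,hiesmayr}.)} If moreover the $u_j$ are
critical points of $E_{\e_j}$ of index at most one, then $\Omega$ is a
minimal region, $\partial\Omega$ has index at most one, and
$E_{\e_j}(u_j) \to \area(\partial\Omega)$ along a subsequence.
\item \emph{(Sharp \cite{sharp}.)} There are only finitely many
minimal surfaces in $M$ with area at most $A$ and index at most one.
\item \emph{(Inauen and Marchese \cite{im}.)} A strictly stable
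oriented minimal surface has less mass than any other homologous
integral cycle sufficiently close to it in the flat norm.
\end{enumerate}
\end{theorem}

The convergence of the energy in (ii) is the multiplicity one theorem
of \cite{cm}.

Let $\Omega_- \subsetneq \Omega_+$ be minimal regions, and let $X$ be
the closure of $\Omega_+ \setminus \Omega_-$. By the maximum
principle, a component of $\partial\Omega_-$ and a component of
$\partial\Omega_+$ are equal or disjoint. So $X$ is a minimal region,
disjoint from the shared components. We call a minimal region $\Omega$
\emph{admissible} for $(\Omega_-,\Omega_+)$ if
$\Omega_- \subset \Omega \subset \Omega_+$ and the surface
$\partial\Omega \cap X$ is stable.

\begin{proposition} \label{prop:nested}
There are minimal regions
$\emptyset = \Omega_0 \subsetneq \cdots \subsetneq \Omega_k = M$,
whose boundaries have area at most $A$ and index at most one, with the
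following property. For each $i$, at most one region is admissible for
$(\Omega_i,\Omega_{i+1})$, and such a region is equal to $\Omega_i$ or
$\Omega_{i+1}$.
\end{proposition}

\begin{proof}
Take $\e_j \to 0$, and take $h_j$ and a chain $\mathcal{C}_j$ from
Proposition \ref{prop:chain}. Write $E_j = E_{\e_j,h_j}$. For fixed
$\e$, solutions of \eqref{eq:ac} subconverge in $C^2$ as $h \to 0$,
and the index does not increase in the limit. So we may take
$|h_j| \le 1/j$ so small that each member of $\mathcal{C}_j$ is within
$1/j$, both uniformly and in energy, of a critical point of $E_{\e_j}$
of index at most one. Note that Theorem \ref{theorem:tools}(i) also
holds for $E_j$.

By Theorem \ref{theorem:tools}(ii) and (iii), there is a finite set of
minimal regions, with boundaries of area at most $A$ and index at most
one, such that each member $u$ of $\mathcal{C}_j$ is $L^1$-close to
$\chi_\Omega$ for one of them, with $E_j(u)$ close to $\Per(\Omega)$.
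The errors tend to zero uniformly as $j \to \infty$. For large $j$ the
map $u \mapsto \Omega$ is well defined and preserves order. After
passing to a subsequence, its image is a fixed chain
$\Omega_0 \subsetneq \cdots \subsetneq \Omega_k$. Fix $i$. There are
consecutive members $u_j < u_j'$ of $\mathcal{C}_j$ converging to
$\chi_{\Omega_i}$ and $\chi_{\Omega_{i+1}}$ respectively.

Let $\Omega$ be admissible. We produce local minimizers near
$\chi_\Omega$ by the method of Kohn and Sternberg \cite{ks}. Apply
Theorem \ref{theorem:tools}(iv) to $\partial\Omega \cap X$, which is
strictly stable as the metric is bumpy. This gives an $r > 0$ such
that $\Per(\Omega') > \Per(\Omega)$ whenever
$\Omega_i \subset \Omega' \subset \Omega_{i+1}$ and
$0 < \|\chi_{\Omega'} - \chi_\Omega\|_1 \le r$.

Take $v_j \to \chi_\Omega$ with $E_j(v_j) \to \Per(\Omega)$. We have
\[ E_j(\max(v_j,u_j)) + E_j(\min(v_j,u_j)) = E_j(v_j) + E_j(u_j). \]
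Since $\min(v_j,u_j) \to \chi_{\Omega_i}$ and
$E_j(u_j) \to \Per(\Omega_i)$, Theorem \ref{theorem:tools}(i) gives
$\limsup E_j(\max(v_j,u_j)) \le \Per(\Omega)$. Truncating from above
by $u_j'$ in the same way, we may assume that $v_j \in [u_j,u_j']$.

Now let $z_j$ minimize $E_j$ among the $v \in [u_j,u_j']$ with
$\|v - \chi_\Omega\|_1 \le r$. Any subsequential limit
$\chi_{\Omega'}$ of the $z_j$ has $\Per(\Omega') \le \Per(\Omega)$, so
$z_j \to \chi_\Omega$. Thus for large $j$ the function $z_j$ is a
local minimizer on $[u_j,u_j']$. A local minimizer between two
solutions is itself a solution, by the usual truncation argument
\cite[proof of Theorem I.2.4]{struwe}. As the chain is saturated,
$z_j$ is $u_j$ or $u_j'$, and so $\Omega$ is $\Omega_i$ or
$\Omega_{i+1}$. If both of these were admissible, then $u_j$ and
$u_j'$ would both be local minimizers for large $j$, contrary to
Proposition \ref{prop:chain}.
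\end{proof}

\subsection{Handles} \label{section:handles}

We now identify the topology of each step in the chain, using area
minimization in an isotopy class.

\begin{theorem}[{Meeks, Simon and Yau
\cite[Theorem 1, Remark 3.27, \S 6]{msy}}] \label{theorem:msy}
Let $Y$ be a compact Riemannian $3$-manifold with strictly mean convex
boundary, and let $S$ be a surface in its interior. There are disjoint
connected embedded minimal surfaces $\Sigma_1, \ldots, \Sigma_r$ in
the interior of $Y$, with $r \ge 0$, each of which is one-sided or
stable, such that isotopies and surgeries turn $S$ into the disjoint
union of:
\begin{enumerate}[(a)]
\item for each $j$, some parallel copies of $\Sigma_j$, or of the
boundary of its regular neighborhood if $\Sigma_j$ is one-sided; and
\item components lying in balls which are disjoint from each other and
from the surfaces in \emph{(a)}.
\end{enumerate}
\end{theorem}

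\begin{proof}[Proof of Theorem \ref{theorem:structure}]
Take the regions of Proposition \ref{prop:nested}, fix $i$, and let
$X$ be the closure of $\Omega_{i+1} \setminus \Omega_i$. It suffices
to give a handle decomposition of $X$ with level surfaces in $M$ of
the required form. As $\Omega_i$ and $\Omega_{i+1}$ are not both
admissible, $\partial X$ has an unstable component $\Sigma$. Passing
to complements and dual handles if necessary, we may assume that
$\Sigma \subset \partial\Omega_i$. The other components of
$\partial\Omega_i$ are then stable.

The graphs of small multiples of the first Jacobi eigenfunction
foliate a neighborhood of each component of $\partial X$. Their mean
curvature vectors point towards the component if it is stable, and
away from it otherwise. Form $Y$ from $X$ by adding such a collar
outside each stable boundary component, and removing one at each
unstable boundary component. Then $\partial Y$ is strictly mean
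convex. By the maximum principle, a connected closed minimal surface
in $Y$ lies in $X$, and is either a component of $\partial X$ or
disjoint from $\partial X$.

Let $\Sigma'$ be the component of $\partial Y$ parallel to $\Sigma$,
and apply Theorem \ref{theorem:msy} to a parallel copy $S$ of
$\Sigma'$. As $S$ changes, let $C$ be the closure of the component of
$Y \setminus S$ that meets $\Sigma'$. We claim that $C$ remains a
compression body with $\partial_+ C = \Sigma'$ and
$\partial_- C \subset S$. It starts as a product. A surgery along a
disc outside $C$ either leaves $C$ alone or attaches a $2$-handle to
$\partial_- C$. A disc inside $C$ with boundary in $\partial_- C$ cuts
off a punctured ball, and what remains is again a compression body.
This proves the claim. Further surgeries turn the components in (b)
into spheres, and filling in the balls that they bound adds
$3$-handles to $C$. So we may ignore those components.

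Let $U$ be the component of $X \setminus \bigcup_j \Sigma_j$
containing $\Sigma$. We have shown that the complement in $U$ of a
neighborhood of the $\Sigma_j$ is a compression body with upper
boundary $\Sigma$. Moreover $U$ contains no other component of
$\partial X$, as $C$ meets $\partial Y$ only in $\Sigma'$. Hence
$\Omega = \Omega_i \cup \overline{U}$ is a minimal region. Each of its
boundary components is either a two-sided $\Sigma_j$ or a component of
$\partial\Omega_i$ other than $\Sigma$, and so is stable. Thus
$\Omega$ is admissible. It is not $\Omega_i$, so it is $\Omega_{i+1}$.

Therefore $\Omega_{i+1}$ is built from $\Omega_i$ by attaching the
$2$-handles and $3$-handles of $C$, and then filling in an $I$-bundle
around each $\Sigma_j$ that lies in the interior of $\Omega_{i+1}$. We
fill in these bundles one at a time. A cell structure on $\Sigma_j$
with one vertex and one face decomposes the bundle, relative to its
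boundary, into one $1$-handle, some $2$-handles and a $3$-handle. Once
a bundle is filled, the net effect on the level surface is to delete
one or two components. So every level surface is obtained from
$\partial\Omega_i$ by surgeries, deletions and at most one tube.
\end{proof}

\subsection{Thin position}

In this section $M$ is closed and admits a hyperbolic metric. We show
that tori and compressible surfaces of genus two may be ignored when
estimating $w(M)$.

\begin{definition}
For a connected surface $\Sigma \subset M$, let
$\kappa(\Sigma) = \genus(\Sigma)$ if $\Sigma$ has genus at least
three, or has genus two and is $\pi_1$-injective. Otherwise let
$\kappa(\Sigma) = 0$. For a disconnected surface, sum over the
components.
\end{definition}

Surgeries and deletions do not increase $\kappa$. A connected surface
has $\genus - 2 \le \kappa \le \genus$, so adding a tube increases
$\kappa$ by at most four. The following is the untelescoping argument
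of \cite{st}, keeping track of $\kappa$.

\begin{proposition} \label{prop:thin}
Any linear splitting of $M$ can be replaced by one with no spheres in
its thick or thin surfaces, whose thick surfaces are unions of
components of the old ones. If $M$ has a linear splitting with
$\kappa(H_i) \le k$ for all $i$, then $w(M) \le k+2$.
\end{proposition}

\begin{proof}
A sphere in a thin surface bounds a ball in $M$. Delete all of the
surfaces in this ball, and regard the ball as a $3$-handle of the
adjacent compression body. When no thin spheres remain there are no
thick ones either, as $M \ne S^3$. This proves the first statement.

Let $|H|$ be the sum of $2g-1$ over the components of $H$ of genus
$g \ge 1$. Among the splittings with $\kappa(H_i) \le k$ for all $i$,
choose one for which the non-increasing list of the numbers $|H_i|$ is
lexicographically least. We may assume that it has no spheres, and no
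empty thick surfaces.

Suppose that essential discs $D \subset C_{2i-1}$ and
$D' \subset C_{2i}$ have disjoint boundaries in $H_i$. Exchanging the
order of the corresponding handles replaces $H_i$ by two thick
surfaces, its surgeries along $D$ and along $D'$. Both have smaller
$|\cdot|$ and no larger $\kappa$, contrary to minimality. Similarly,
if $C_{2i}$ were a product, then
$C_{2i-1} \cup C_{2i} \cup C_{2i+1}$ would be a compression body and
we could omit $H_i$. So $C_{2i}$ is not a product, and by symmetry
neither is $C_{2i-1}$.

It follows that all components of $C_{2i-1} \cup C_{2i}$ but one are
products, and that the remaining one has a strongly irreducible
Heegaard splitting into two non-trivial compression bodies. By Casson
and Gordon \cite{cg}, a manifold with such a splitting has
incompressible boundary. So the thin surfaces are incompressible in
$M$, and their components have genus at least two, as $M$ is
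atoroidal. All components of $H_i$ but one are parallel to thin
components, and so have $\kappa = \genus$. Hence
$\genus(H_i) \le \kappa(H_i) + 2$.
\end{proof}

\subsection{Area and genus}

Let $\Sigma$ be a connected two-sided minimal surface of genus $g$,
with Gauss curvature $K$, unit normal $\nu$ and orthonormal frame
$e_1,e_2$. Its second variation is
$Q(\phi) = \int_\Sigma |\nabla\phi|^2 - V\phi^2$, where by the Gauss
equation
\begin{align*}
V = |\II|^2 + \Ric(\nu,\nu) &= \Ric(e_1,e_1) + \Ric(e_2,e_2) - 2K \\
&= \tfrac12 \mathrm{Scal} - K + \tfrac12 |\II|^2 .
\end{align*}
The Gauss--Bonnet formula gives
\begin{align}
4 \area(\Sigma) &\ge 8\pi(g-1) - \textstyle\int V
&& \text{if } \Ric \ge -2, \label{eq:ricci} \\
3 \area(\Sigma) &\ge 4\pi(g-1) - \textstyle\int V
&& \text{if } \mathrm{Scal} \ge -6. \label{eq:scalar}
\end{align}
If $\Sigma$ is stable then $\int V \le 0$. If $\Sigma$ has index one,
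the argument of Hersch and of Yang and Yau \cite{yy} gives
\begin{equation} \label{eq:yy}
\textstyle\int V \le 8\pi \lfloor (g+3)/2 \rfloor,
\end{equation}
compare \cite[Lemma 22]{mr}. This is too weak to give the slope
$\alpha$, and says nothing in \eqref{eq:scalar}. We improve it for
large $g$ by averaging the test functions in Cheng's two ball argument
\cite{cheng}, with a choice of scale in the spirit of Korevaar
\cite{korevaar}.

\begin{proposition} \label{prop:index}
For each $\theta > 1$ there is a constant $b_\theta$ with the
following property. Let $\Sigma$ be a closed connected orientable
Riemannian surface of genus $g \ge 2$, and let $V$ be a smooth
function such that $Q(\phi) = \int |\nabla\phi|^2 - V\phi^2$ has index
at most one. Then
\[ \int_\Sigma V \le \theta\pi(g-1) + b_\theta . \]
\end{proposition}

\begin{proof}
The statement is conformally invariant if we keep the measure $V\,dA$
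fixed, so we may assume that $\Sigma = \HH^2/G$ is hyperbolic. Call a
ball \emph{stable} if $Q \ge 0$ on the functions vanishing outside it.

Let $\varphi$ be a smooth radial function on $\HH^2$, supported in a
ball of radius $r$, with $\int \varphi^2 = 1$ and
$\int |\nabla\varphi|^2 = \lambda$. For $x,y \in \Sigma$ put
\[ f_y(x) = \Big( \sum_{\gamma \in G}
\varphi\big(d(\tilde x, \gamma \tilde y)\big)^2 \Big)^{1/2}. \]
Then $f_y$ is Lipschitz and vanishes outside $B(y,r)$. By unfolding
and the Cauchy--Schwarz inequality, $\int_\Sigma f_y(x)^2 \, dy = 1$
and $\int_\Sigma |\nabla f_y(x)|^2 \, dy \le \lambda$. If all balls of
radius $r$ are stable, then $Q(\zeta f_y) \ge 0$ for every Lipschitz
function $\zeta$. Integrating over $y$, the cross term vanishes, and
we obtain
\begin{equation} \label{eq:average}
\int V \zeta^2 \le \int |\nabla\zeta|^2 + \lambda \int \zeta^2 .
\end{equation}

The bottom of the spectrum of $\HH^2$ is $1/4$, so there is an
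$R = R(\theta)$ such that we may take $r = R$ and
$\lambda \le \theta/4$. If all balls of radius $R$ are stable, then
\eqref{eq:average} with $\zeta = 1$ gives $\int V \le \theta\pi(g-1)$.

Otherwise, as all sufficiently small balls are stable, there is an
$s \le R$ such that all balls of radius $s/2$ are stable but some ball
$B(p,s)$ is not. Since the index is at most one, $Q \ge 0$ on the
functions vanishing on $B(p,s)$. Let $\vartheta$ be a
$(\pi/2s)$-Lipschitz function equal to $0$ on $B(p,s)$ and to $\pi/2$
outside $B(p,2s)$. Add the inequality $Q(\sin\vartheta) \ge 0$ to
\eqref{eq:average}, taken with $\zeta = \cos\vartheta$, $r = s/2$ and
$\lambda = O(s^{-2})$. This gives
\[ \int V \le \Big( \frac{\pi^2}{4s^2} + \lambda \Big)
\area(B(p,2s)). \]
The area is $O(s^2)$, and the implied constants depend only on $R$. So
the right hand side is bounded in terms of $\theta$.
\end{proof}

Taking $V = \lambda_1(\Sigma)$ shows that
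$\lambda_1(\Sigma)\area(\Sigma) \le (\pi + o(1))g$ for all metrics on
a surface of genus $g \to \infty$. This improves the coefficient
$4(3-\sqrt5)\pi$ of Ros \cite{ros}, and is optimal by Hide and Magee
\cite{hide-magee}. We only need the case $\theta = 2$.

\subsection{The constant $\alpha$}

A quasi-Fuchsian manifold contains a surface of least area among its
homotopy equivalences, and this surface is embedded, see Freedman,
Hass and Scott \cite{fhs}.

\begin{proposition} \label{prop:alpha}
We have
$\pi < \alpha \le 48 \arctan\big( (\sqrt5-2)(\sqrt3-\sqrt2) \big)
< 3.6$.
\end{proposition}

\begin{proof}
A least area surface of genus two satisfies
$0 \le Q(1) = 4\area - 8\pi$, so $\alpha \ge \pi$. If $\alpha = \pi$,
there are such surfaces $\Sigma_j$ with $Q_j(1) \to 0$. Schoen's
estimate \cite{schoen} bounds their second fundamental forms. Their
curvatures therefore lie in a fixed interval $[-c,-1]$, and by the
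Margulis Lemma each contains an embedded disc of a fixed radius.
Lifted to $\HH^3$, these discs subconverge smoothly to a minimal disc.
As $Q_j \ge 0$, we have $Q_j(1,\phi)^2 \le Q_j(1) Q_j(\phi)$. So
$\int (2 - |\II|^2)\phi = 0$ for every test function $\phi$ on the
limit disc. Hence $|\II|^2 = 2$ and $K = -2$ there. But $\II$ is the
real part of a holomorphic quadratic differential, and if this has
constant non-zero norm then the metric is flat. So $\alpha > \pi$.

For the upper bound, let $1 < x < 3/2$, and consider the four unit
vectors
\[ \tfrac{1}{2\sqrt2} \big( \sqrt{2x-1},\ \pm\sqrt{2x+3},\
\pm\sqrt{2x+1},\ \pm\sqrt{3-2x} \big) \]
in Minkowski space of signature $(-,+,+,+)$ which have an even number
of minus signs. Each has inner products $0$, $-1/2$ and $-x$ with the
other three. They are the outward normals of a polyhedron in $\HH^3$
with four faces, in which the faces meet cyclically at angles
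$\pi/2,\pi/3,\pi/2,\pi/3$, and opposite faces are ultraparallel. By
Poincar\'e's theorem, the reflections in the faces generate a convex
cocompact group isomorphic to the reflection group of a hyperbolic
quadrilateral with these angles. Its rotation subgroup has signature
$(2,3,2,3)$. Sending the generators to $3,2,3,4 \in \Z/6$, we obtain
as kernel a surface group $\Gamma$ of genus two and of index $12$ in
the reflection group. It is convex cocompact, hence quasi-Fuchsian.

The plane on which the last coordinate vanishes meets the polyhedron
in a rhombus, with one side in each face. Its half-diagonals $p$ and
$q$ satisfy
\[ \tanh^2 p = \frac{2x-1}{2x+3}, \qquad
\tanh^2 q = \frac{2x-1}{2x+1}. \]
The orbit of the rhombus is an equivariant plane, and so gives a
homotopy equivalence from the genus two surface to $\HH^3/\Gamma$ made
of $12$ rhombi. A right triangle with legs $p$ and $q$ has area
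$2\arctan(\tanh\frac p2 \tanh\frac q2)$, and so
$2\alpha \le 96 \arctan(\tanh\frac p2 \tanh\frac q2)$. As $x \to 1$ we
have $\tanh\frac p2 \to \sqrt5-2$ and
$\tanh\frac q2 \to \sqrt3-\sqrt2$. The resulting bound for $\alpha$ is
$3.594\ldots$
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{theorem:main}
and \ref{theorem:variable}]
Let $a$ be $\alpha$, $\pi$ or $2\pi/3$, according to the case. Fix
$\delta > 0$. Approximating and rescaling, replace the metric by a
bumpy one with the same lower bound on Ricci or scalar curvature,
changing all areas by a factor between $1-\delta$ and $1+\delta$. In
the hyperbolic case we arrange that $\Ric \ge -2$ and that the
sectional curvature is negative. Apply Theorem
\ref{theorem:structure}, and let $S$ be one of the minimal surfaces
that it provides. At most one component of $S$ is unstable.

Let $\Sigma$ be a stable component, of genus $g$. We claim that
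\begin{equation} \label{eq:stable}
\area(\Sigma) \ge (1-\delta) \, a \, \kappa(\Sigma).
\end{equation}
We may assume that $g \ge 2$, so that $g-1 \ge g/2$. In the two cases
of Theorem \ref{theorem:variable}, the claim then follows from
\eqref{eq:ricci} and \eqref{eq:scalar}. In the hyperbolic case with
$g \ge 3$, \eqref{eq:ricci} gives
$\area(\Sigma) \ge 4\pi g/3 > \alpha g$. There remains the hyperbolic
case in which $\Sigma$ has genus two and is $\pi_1$-injective. By
Thurston and Bonahon \cite{bonahon}, either $\Sigma$ is
quasi-Fuchsian, or it cuts $M$ into $I$-bundles. In the first case
\eqref{eq:stable} holds by the definition of $\alpha$. In the second
case $w(M) \le 4$, and the theorem is trivial for $b \ge 4\alpha$.

Now let $\Sigma$ be unstable, of genus $g \ge 2$. By Proposition
\ref{prop:index} with $\theta = 2$, the area of $\Sigma$ is at least
$\frac{3\pi}{2}(g-1) - b_2/4$ if $\Ric \ge -2$, and at least
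$\frac{2\pi}{3}(g-1) - b_2/3$ if $\mathrm{Scal} \ge -6$. As
$\alpha < 3\pi/2$, in all cases
$\area(\Sigma) \ge a\kappa(\Sigma) - b'$ for a universal constant
$b'$. Summing over the components gives
$(1-\delta) a \kappa(S) \le A + b'$. Each level surface derived from
$S$ has $\kappa \le \kappa(S) + 4$, so by Proposition \ref{prop:thin},
\[ w(M) \le \frac{A + b'}{(1-\delta)a} + 6 . \]
Letting $A$ decrease to the Morse area and $\delta \to 0$ gives the
three lower bounds.

For the explicit inequality, note that in negative curvature every
component of $S$ has genus $g \ge 2$. By \eqref{eq:ricci} and
\eqref{eq:yy}, a stable component has area at least $\pi g$, and an
unstable one has area at least $\pi(g-5)$. So
$\genus(S) \le A/\pi + 5$, and every level surface has genus at most
$A/\pi + 6$.
\end{proof}

\section{Scharlemann--Thompson width bounds Morse area}
\label{section:upper}

In this section we deduce the upper bound from two results of min-max
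theory. For a Morse function $f$ on a closed Riemannian $3$-manifold,
let
\[ W(f) = \inf_{\Psi} \, \max_t \,
\area\big( \Psi_t(f^{-1}(t)) \big), \]
where $\Psi_t$ ranges over smooth families of diffeomorphisms isotopic
to the identity. The first result is the Simon--Smith theorem
\cite{cdl}, in the form proved by Ketover
\cite[Theorem 1.2 and the remarks following it]{ketover}.

\begin{theorem}[\cite{cdl,ketover}] \label{theorem:ketover}
There is a non-empty collection of disjoint connected embedded minimal
surfaces $\Sigma_j$, possibly one-sided, and there are integers
$n_j \ge 1$, with $W(f) = \sum n_j \area(\Sigma_j)$. Isotopies,
surgeries and deletions turn some regular level set of $f$ into a
surface consisting of an $n_j$-fold cover of each $\Sigma_j$.
\end{theorem}

The second says that any sweepout can be made monotone at arbitrarily
small cost in area. We need the following case.

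\begin{theorem}[{\cite[Theorem 1.4]{cl}}] \label{theorem:cl}
For every Morse function $f$ we have $\MA(M) \le W(f)$.
\end{theorem}

\begin{proposition} \label{prop:upper}
Let $M$ be closed and hyperbolic. Then $\MA(M) \le 4\pi(w(M)-1)$.
Furthermore, there is a region $\Omega$ with
$\frac13 \le \vol(\Omega)/\vol(M) \le \frac23$ whose boundary has
genus at most $w(M)$ and area at most $4\pi w(M)$.
\end{proposition}

\begin{proof}
A linear splitting of least width gives a Morse function $f$ whose
regular level sets have genus at most $w(M)$. Let $S$ be the final
surface in Theorem \ref{theorem:ketover}. It is non-empty and has
genus at most $w(M)$. Minimal surfaces in $M$ have curvature at most
$-1$, so
\[ W(f) \le -2\pi \sum n_j \chi(\Sigma_j) = -2\pi\chi(S)
\le 4\pi(w(M)-1). \]
The first statement follows from Theorem \ref{theorem:cl}. For the
second, take a nearly optimal family $\Psi_t$. The volume of
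$\Psi_t(f^{-1}(-\infty,t])$ is continuous in $t$, so a suitable
regular value gives $\Omega$.
\end{proof}

\section{The slopes are optimal} \label{section:sharp}

We now construct the examples that complete the proofs of Theorems
\ref{theorem:main} and \ref{theorem:variable}. Long cyclic covers are
used to study generalized Heegaard splittings by Lackenby
\cite{lackenby}, and metrics of large width with many small necks
appear in Montezuma \cite{montezuma}.

\subsection{Covers with many lanes} \label{section:covers}

We use Agol's theorem \cite{agol} that finitely generated subgroups of
cocompact Kleinian groups are separable. The first step is a variation
on an argument of Long and Niblo \cite{ln}.

\begin{proposition} \label{prop:two}
Let $F$ be a connected quasi-Fuchsian surface embedded in a closed
hyperbolic $3$-manifold. Then $F$ lifts homeomorphically to a finite
cover $N$ containing a connected incompressible surface $F'$, disjoint
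from $F$, such that $N \setminus (F \cup F')$ is connected.
\end{proposition}

\begin{proof}
Suppose first that $F$ separates. Then $\pi_1 F$ is a proper subgroup
of the fundamental group of each side. By separability there is a
normal subgroup $J$ of finite index such that $J \pi_1 F$ contains
neither of these two groups. In the cover corresponding to $J$,
consider the graph dual to the preimage of $F$. Each vertex has
valence at least two, so the graph contains a cycle. The deck group is
transitive on edges, so no edge separates. In the intermediate cover
corresponding to $J \pi_1 F$, the surface $F$ has a lift whose
preimage is a single one of these non-separating surfaces. So this
lift is non-separating.

We may therefore assume that $F$ is non-separating, with complement
$X$. As $F$ is not a fiber, the subgroup $\pi_1 F < \pi_1 X$ given by
the positive side of $F$ is proper \cite[Theorem 10.2]{hempel}. Let
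$N$ be a finite cover whose group contains $\pi_1 F$ but not
$\pi_1 X$. Orient the graph dual to the preimage of $F$ towards the
positive side. Each vertex has an incoming edge, and the vertex on the
positive side of the lift of $F$ has at least two. So the graph has
more edges than vertices. The lift of $F$ is non-zero in homology, so
deleting its edge leaves a connected graph, which contains a cycle.
Let $F'$ correspond to an edge of this cycle.
\end{proof}

Fix such $N$, $F$ and $F'$, a Riemannian metric on $N$, and
$\delta > 0$. Choose disjoint collars $F \times [-1,1]$ and
$F' \times [-1,1]$ such that each $F \times \{s\}$ has area at most
$\area(F) + \delta$. Cut $N$ along $F \cup F'$ to obtain a connected
manifold $P$, with boundary components $F_\pm$ and $F'_\pm$.

\begin{definition}
For integers $n, m \ge 3$ and $L \ge 1$, take copies $P_{i,j}$ of $P$,
with $i \in \Z/m$ and $j \in \Z/nL$. Glue $F'_+ \subset P_{i,j}$ to
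$F'_- \subset P_{i,j+1}$. Glue $F_+ \subset P_{i,j}$ to
$F_- \subset P_{i+1,j}$ if $L$ divides $j$, and to
$F_- \subset P_{i,j}$ otherwise. The result is a connected cover
$N(n,L,m)$ of $N$. We call the $P_{i,j}$ \emph{blocks}. The blocks
with a fixed $i$ form a \emph{column}, and those with a fixed $j$
divisible by $L$ form a \emph{lane}. There are $n$ lanes. A
\emph{wall} is a union of $n$ lifts of some $F \times \{s\}$, one in
each lane, lying between the same two consecutive columns.
\end{definition}

\begin{proposition} \label{prop:sweep}
There is a constant $c$, independent of $n$, $L$ and $m$, such that
$M = N(n,L,m)$ satisfies
\[ \MA(M) \le 2n(\area(F) + \delta) + c
\qquad \text{and} \qquad w(M) \le 2n \genus(F) + c . \]
\end{proposition}

\begin{proof}
Number the blocks in the lexicographic order of $(i,j)$, where
$0 \le i < m$ and $0 \le j < nL$. Remove the collars that join
distinct blocks. On what remains of the $k$-th block, choose a Morse
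function with values in $[2k,2k+1]$, equal to $2k$ on the boundary
components facing earlier blocks, and to $2k+1$ on those facing later
ones. There are finitely many configurations, so up to adding
constants we need only finitely many functions. Extend across each
collar by a strictly monotone function of the collar coordinate.

A level set of the resulting Morse function meets at most one of the
truncated blocks, in a set of bounded area and genus. The rest of it
consists of at most two lifts of slices $F \times \{s\}$ in each lane,
and at most two lifts of slices $F' \times \{s\}$.
\end{proof}

For bounds in the other direction, we show that a region of
intermediate volume must nearly contain one wall and nearly miss
another.

\begin{proposition} \label{prop:walls}
Fix $n$, $L$ and $A$. For each $m$, let $\Omega \subset N(n,L,m)$ be a
region containing between one third and two thirds of the volume, with
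$\area(\partial\Omega) \le A$. Then for large $m$ there are disjoint
walls $W^+$ and $W^-$, transverse to $\partial\Omega$, such that
\[ \area(W^+ \setminus \Omega), \qquad \area(W^- \cap \Omega), \qquad
\mathrm{length}(W^\pm \cap \partial\Omega) \]
all tend to zero as $m \to \infty$, uniformly in $\Omega$.
\end{proposition}

\begin{proof}
Let $U_i$ be the union of columns $i$ and $i+1$. These sets are
connected, and their isometry type does not depend on $i$ or $m$. Fix
a small $\eta > 0$. For all but $2A/\eta$ indices $i$ we have
$\area(\partial\Omega \cap U_i) \le \eta$. For such $i$, the relative
isoperimetric inequality shows that either $U_i \setminus \Omega$ or
$U_i \cap \Omega$ has volume $O(\eta)$. By the assumption on the
volume of $\Omega$, both alternatives occur once $m$ is large. Choose
an index of each kind. Averaging over $s$ in the collars between the
two columns, using the coarea formula and Sard's theorem, gives walls
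for which the three quantities are $O(\eta)$.
\end{proof}

\subsection{The lower slopes}

We first show that the long columns prevent any saving of genus from
joining different lanes.

\begin{proposition} \label{prop:width}
For each $n \ge 3$ there are $L$ and $m$ with $w(N(n,L,m)) \ge 4n$.
\end{proposition}

\begin{proof}
The statement is topological, so we use the hyperbolic metric. Choose
$\ell > 0$ such that, in any slice $F \times \{s\}$ or
$F' \times \{s\}$, disjoint simple closed curves of total length less
than $\ell$ bound discs covering less than a quarter of the area.
Suppose that $w(N(n,L,m)) < 4n$, and let $\Omega$ be the region given
by Proposition \ref{prop:upper}. Then $S = \partial\Omega$ has genus
less than $4n$ and area at most $16\pi n$.

In each column there are $L$ collars of lifts of $F'$ between
consecutive lanes. One of these meets $S$ in area at most
$16\pi n/L$. If $L$ is large in terms of $n$, the coarea formula gives
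a slice of this collar which meets $S$ transversely in length less
than $\ell$. Choose such a slice in every column, between every pair
of consecutive lanes. Then take $m$ so large that Proposition
\ref{prop:walls} gives walls $W^\pm$ that meet $S$ in length less than
$\ell$, and such that more than half of each component of $W^+$ is
inside $\Omega$, and more than half of each component of $W^-$ is
outside.

The chosen slices and the two walls cut the manifold into $2n$ pieces,
two for each lane. Each piece has one boundary component in $W^+$ and
one in $W^-$. Surger $S$ along the small discs bounded by its
intersections with the cutting surfaces, innermost first. We obtain a
surface $S'$ in the interior of the pieces, with
$\genus(S') \le \genus(S)$.

Let $R$ be a piece. There is an arc in $R$ from a point of
$W^+ \cap \Omega$ to a point of $W^- \setminus \Omega$ which avoids
the neighborhoods of the discs in which the surgeries took place. It
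crosses $S$, and hence $S'$, an odd number of times. So some component
of $S'$ in $R$ is non-zero in $H_2(R;\Z/2)$. The cutting surfaces are
incompressible, so $R$ is aspherical and every abelian subgroup of
$\pi_1 R$ is cyclic. Spheres and tori in $R$ are therefore
null-homologous, and this component has genus at least two. Summing
over the pieces gives $\genus(S') \ge 4n$, a contradiction.
\end{proof}

Next we realize nearly optimal genus two surfaces in closed manifolds.

\begin{proposition} \label{prop:realize}
For each $\delta > 0$ there is a closed hyperbolic $3$-manifold
containing an embedded quasi-Fuchsian surface of genus two with area
less than $2\alpha + \delta$.
\end{proposition}

\begin{proof}
Choose a quasi-Fuchsian group $\Gamma$ whose least area surface has
area less than $2\alpha + \delta$. Brooks \cite{brooks} proved that a
convex cocompact Kleinian group has arbitrarily small quasiconformal
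deformations which are contained in cocompact Kleinian groups. A small
deformation preserves the area bound, so we may assume that $\Gamma$
lies in a cocompact group $G < \mathrm{PSL}_2(\mathbb{C})$.

We claim that $\Gamma J$ is torsion free for some normal subgroup $J$
of finite index in $G$. The group $G$ has finitely many conjugacy
classes of torsion elements. If the claim failed, then by compactness
the closure of $\Gamma$ in the profinite completion $\widehat G$ would
contain a conjugate of a non-trivial torsion element of $G$. All
finite index subgroups of $\Gamma$ are separable in $G$, so this
closure is $\widehat\Gamma$. But $\widehat\Gamma$ is torsion free:
surface groups are good in the sense of Serre, so it has cohomological
dimension two. This proves the claim.

The least area surface is embedded in $\HH^3/\Gamma$. By separability
and Scott's criterion \cite{scott}, it embeds in a finite cover of the
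closed manifold $\HH^3/\Gamma J$.
\end{proof}

\begin{proof}[Proof that the lower slopes in Theorems
\ref{theorem:main} and \ref{theorem:variable} are optimal]
Take $F$ from Proposition \ref{prop:realize}, and $N$ from Proposition
\ref{prop:two}. Let $M_n = N(n,L,m)$ be the covers in Proposition
\ref{prop:width}. Then $w(M_n) \ge 4n$, and for any metric on $N$,
Proposition \ref{prop:sweep} gives
\begin{equation} \label{eq:ratio}
\limsup_{n \to \infty} \frac{\MA(M_n)}{w(M_n)}
\le \frac{\area(F) + \delta}{2}.
\end{equation}
For the hyperbolic metric the right hand side is at most
$\alpha + \delta$, and $\delta$ is arbitrary.

For Theorem \ref{theorem:variable}, give $N$ a metric which is a
product $dt^2 + g_F$ near $F$, where $g_F$ is hyperbolic. Rescale it
by a large factor, so that $\Ric \ge -2$. Replace part of the product
by a long neck $dt^2 + \varphi(t)^2 g_F$, in which $\varphi$ decreases
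slowly to a value $\varphi_0$ and then slowly increases again. The
Ricci eigenvalues in the neck are as close as we like to
$(0,-\varphi^{-2},-\varphi^{-2})$. So we can keep $\Ric \ge -2$ for
any $\varphi_0^2 > 1/2$, and $\mathrm{Scal} \ge -6$ for any
$\varphi_0^2 > 1/3$. Place $F$ at the narrowest slice, where it has
area $4\pi\varphi_0^2$. The right hand side of \eqref{eq:ratio} can
then be made arbitrarily close to $\pi$ and to $2\pi/3$ respectively.
\end{proof}

\subsection{The upper slope}

Here we need a totally geodesic surface that nearly minimizes area in
its homology class, and we certify this by a vector field. The
construction is close to Bergeron's study \cite{bergeron} of the
harmonic forms dual to geodesic cycles in congruence covers.

\begin{proposition} \label{prop:calibrate}
For each $\delta > 0$ there is a closed hyperbolic $3$-manifold
containing a connected embedded totally geodesic surface $F$ of genus
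greater than $1/\delta$, and a divergence free vector field $\xi$ with
$|\xi| \le 1+\delta$ whose flux through $F$ is at least
$(1-\delta)\area(F)$.
\end{proposition}

\begin{proof}
The form $-7x_0^2 + x_1^2 + x_2^2 + x_3^2$ is anisotropic over
$\mathbb{Q}$, so its integral special orthogonal group gives a
cocompact lattice $\Lambda$ acting on $\HH^3$. Let $\Lambda(k)$ be the
principal congruence subgroup of level $k$. Fix a large $k_0$, and let
$\Gamma$ be the stabilizer of $(0,0,0,1)$ in the torsion free group
$\Lambda(k_0)$. It acts cocompactly on the plane $x_3 = 0$, and the
quotient $F$ has genus greater than $1/\delta$ if $k_0$ is large.

For $k \ge k_0$, the groups $\Gamma\Lambda(k!)$ decrease to $\Gamma$.
So any compact subset of $\HH^3/\Gamma$ embeds in
$M_k = \HH^3/\Gamma\Lambda(k!)$ for large $k$. Burger and Sarnak
\cite{bs} showed that the congruence quotients of $\HH^3$ by $\Lambda$
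have $\lambda_1$ bounded below by a positive constant, and so the same
holds for the $M_k$.

The metric on $\HH^3/\Gamma$ is $dt^2 + \cosh^2 t \, g_F$, and the
vector field $\partial_t / \cosh^2 t$ is divergence free. Let
$\beta(t)$ be a cutoff function with $|\beta'| \le 2$, equal to $1$
for $|t| \le R-1$ and to $0$ for $|t| \ge R$. For large $k$ we may
regard $\xi_0 = \beta \, \partial_t / \cosh^2 t$ as a vector field on
$M_k$. Its divergence is $\beta'/\cosh^2 t$, which tends to zero in
both $L^\infty$ and $L^2$ as $R \to \infty$. Solve
$\Delta p = \dv \xi_0$ on $M_k$, with $\int p = 0$. The bound on
$\lambda_1$ gives $\|p\|_2 \to 0$, uniformly in $k$. The $M_k$ cover a
fixed closed manifold, so interior elliptic estimates give
$\sup |\nabla p| \to 0$. For large $R$ we may take
$\xi = \xi_0 - \nabla p$.
\end{proof}

\begin{proof}[Proof that the upper slope in Theorem \ref{theorem:main}
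is optimal]
Take $F$ and $\xi$ from Proposition \ref{prop:calibrate}, and let $g$
be the genus of $F$. Take $N$ from Proposition \ref{prop:two}, and
lift $\xi$ to $M = N(n,1,m)$. The flux of $\xi$ through any wall is at
least $n(1-\delta)\,4\pi(g-1)$.

Fix $n$ and let $m \to \infty$. By Proposition \ref{prop:sweep},
$\MA(M)$ stays bounded. Choose a Morse function whose level sets have
area at most $\MA(M) + 1$, and a regular sublevel set $\Omega$
containing between one third and two thirds of the volume. The walls
$W^\pm$ of Proposition \ref{prop:walls} divide $M$ into two parts. In
each part $R$, the divergence theorem applied to $\Omega \cap R$ gives
\[ (1+\delta) \area(\partial\Omega \cap R)
\ge n(1-\delta) \, 4\pi(g-1) - o(1). \]
Adding the two inequalities, for large $m$ we have
\[ \MA(M) \ge 2n \, \frac{1-\delta}{1+\delta} \, 4\pi(g-1) - 2 . \]
On the other hand $w(M) \le 2ng + c$, by Proposition \ref{prop:sweep}.
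As $n \to \infty$ the Morse area tends to infinity, and hence so does
the width, by Proposition \ref{prop:upper}. Since $g > 1/\delta$, we
conclude that
\[ \limsup_{w(M) \to \infty} \frac{\MA(M)}{w(M)}
\ge 4\pi \, \frac{(1-\delta)^2}{1+\delta}. \]
Letting $\delta \to 0$ completes the proof of Theorem
\ref{theorem:main}.
\end{proof}

\end{document}
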